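\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ue}{\mathbf u}
\newcommand{\ve}{\mathbf v}
\newcommand{\we}{\mathbf w}
\newcommand{\av}{\mathbf a}
\newcommand{\Av}{\mathbf A}
\newcommand{\n}{\mathbf n}
\newcommand{\E}{\mathcal E}
\newcommand{\Rg}{\mathcal R}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{The Prandtl--Batchelor theorem for arbitrary stationary
Navier--Stokes flows in plane and axially symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider steady viscous incompressible flows driven by the boundary of a
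bounded plane or axially symmetric domain. Prandtl (1904) and Batchelor (1956)
predicted that at large Reynolds numbers the vorticity is constant in every
region of closed stream lines. For impermeable walls we prove this for every
solution, with an exponentially small error. Nothing is assumed about the
convergence of the solutions or the shape of their stream lines. In the plane we
also find the structure of weak vanishing viscosity limits, and for permeable
walls we replace Hopf's exponential a priori estimate by a polynomial one. The
proof rests on Bernoulli's law with a viscous remainder.
\end{abstract}

\section{Introduction}

Let $\Omega=\Omega_0\setminus\bigcup_{j=1}^N\bar\Omega_j\subset\R^2$ be a bounded
domain whose boundary is formed by $N+1$ disjoint closed $C^\infty$-curves
$\Gamma_j=\partial\Omega_j$. We are concerned with the behaviour, for small
viscosity $\nu\in(0,\frac12]$, of the solutions of
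\begin{equation}\label{NS}
\left\{\begin{array}{rcll}
-\nu\Delta\ue+(\ue\cdot\nabla)\ue+\nabla p&=&0&\text{in }\Omega,\\
\dv\ue&=&0&\text{in }\Omega,\\
\ue&=&\av&\text{on }\partial\Omega.
\end{array}\right.
\end{equation}
The boundary value $\av\in C^\infty(\partial\Omega)$ does not depend on $\nu$ and
satisfies
\begin{equation}\label{flux}
\int_{\Gamma_j}\av\cdot\n\,ds=0,\qquad j=0,\dots,N.
\end{equation}
By Leray's theorem \cite{Leray} the problem is solvable for every $\nu$, and its
weak solutions are smooth in $\bar\Omega$. There may be many of them, and
``solution'' below means any one. By \eqref{flux} a solution has a single-valued
stream function: $\ue=\nabla^\perp\psi$, and $\omega=\Delta\psi$ is the vorticity.

Prandtl \cite{Prandtl} and Batchelor \cite{Batchelor} predicted that, as
$\nu\to0$, the vorticity becomes constant in each region of closed stream lines.
The argument is short. On a closed stream line $\oint\partial_n\omega\,ds=0$. If
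$\omega$ converges, together with its gradient, to a function $F(\psi)$, and if the
limit stream lines are nested smooth curves, then $F'\oint|\ue|\,ds=0$. The
difficulty lies in these hypotheses. For impermeable walls the known estimate valid
for all solutions is $\|\nabla\ue\|_{L^2}\le C\nu^{-1/2}$ \cite{Wang}. When fluid
crosses the boundary, Hopf's method \cite{Hopf} gives only bounds exponential in
$1/\nu$ (see, e.g., \cite{MR}). Neither gives compactness, and the limit may be
expected to carry vortex sheets. The problem is to prove the prediction for the
solutions of \eqref{NS} as they are. It is a part of the question on the inviscid
limit of stationary flows in Yudovich's list \cite{Yudovich}.

The earlier results known to us are of two kinds. In the first, particular
solutions with the predicted behaviour are constructed near a rigid rotation, the
constant being selected by the boundary layer (see \cite{Wood}, \cite{Kim} for the
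asymptotic theory and \cite{FGLT}, \cite{DIN} for rigorous constructions). In the
second, convergence to a classical Euler flow is assumed. The closest result of this
kind is due to Gui, Xie and Xu \cite{GXX}, who dispensed with nested stream lines
and showed that such limits in bounded domains have constant vorticity. For a passive
scalar in a \emph{fixed} nondegenerate cellular flow, homogenization in the cells
was proved in \cite{NPR}, \cite{FKR}, with constants depending on the flow.

To state our results, call a connected open set $G\subset\Omega$ an \emph{eddy} if
for some $-\infty\le\alpha<\beta\le+\infty$
\begin{equation}\label{eddy}
\alpha<\psi<\beta\ \text{ in }G,\qquad \psi\in\{\alpha,\beta\}\ \text{ on }\partial G,
\end{equation}
and put $G_h=\{x\in G:\alpha+h<\psi(x)<\beta-h\}$. Every closed stream line in
$\Omega$ without stagnation points lies in an eddy. So does every point at which
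$\psi\notin\psi(\partial\Omega)$: the components of
$\{\psi\notin\psi(\partial\Omega)\}$ are eddies. The main result in the plane is the
following.

\begin{theo}\label{T1}
Let $\ue$ be a solution of \eqref{NS}, \eqref{flux}, let $G$ be an eddy, $h>0$, and
let $K$ be a connected component of $G_h$. Then, with $c_N=(430\sqrt{N+1})^{-1}$,
\begin{equation}\label{main1}
\osc_K\omega\le\exp\Big(1-\frac{c_N\,h^{3/2}}{\nu^{1/2}\|\ue\|_{L^2(G\setminus G_h)}}\Big)
\osc_G\omega .
\end{equation}
If $\av\cdot\n=0$ on $\partial\Omega$, then
\begin{equation}\label{main2}
\osc_K\omega\le C\nu^{-31}\exp\big(-c\,h\,\nu^{-1/4}\big),
\end{equation}
where $c,C>0$ depend only on $\Omega$ and $\av$.
\end{theo}

For impermeable walls $\psi(\partial\Omega)$ consists of at most $N+1$ numbers. So
for any solution, and any $m$, the vorticity is constant up to $O(\nu^m)$ on each
component of the set where $\psi$ differs from these numbers by more than
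$C_m\nu^{1/4}\ln(1/\nu)$. Estimate \eqref{main1} has two further consequences, in
which $\av\cdot\n$ need not vanish.

\begin{theo}\label{T2}
Every solution of \eqref{NS}, \eqref{flux} satisfies
$\|\nabla\ue\|_{L^2(\Omega)}\le C\nu^{-3}\ln^2(1/\nu)$, where $C=C(\Omega,\av)$.
\end{theo}

\begin{theo}\label{T3}
Let $\ue_k$ be solutions of \eqref{NS}, \eqref{flux} with viscosities $\nu_k\to0$,
and let $M_k\ge1$ be numbers such that
$\ve_k=\ue_k/M_k\rightharpoonup\ve=\nabla^\perp\psi$ weakly in $L^2(\Omega)$. Put
$\Sigma=\psi(\partial\Omega)$. Then there is an open set $\E\subset\Omega$ such that

{\rm(i)} $\psi\in\Sigma$ almost everywhere in $\Omega\setminus\E$;

{\rm(ii)} in $\E$ the function $\psi$ is smooth, $\psi\notin\Sigma$, and $\Delta\psi$
is locally constant; moreover, $\dist(\psi(x),\Sigma)\to0$ as $x\to\partial\E$;

{\rm(iii)} $\ve_k\to\ve$ and $\curl\ve_k\to\curl\ve$ locally uniformly in $\E$.
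\end{theo}

Every sequence of solutions has a subsequence to which Theorem~\ref{T3} applies: take
$M_k=1$ if the energies are bounded, and $M_k=1+\|\ue_k\|_{L^2}$ otherwise. For
impermeable walls $\ve=0$ almost everywhere outside $\E$. The limit then consists of
eddies of constant vorticity and of fluid at rest, possibly separated by vortex
sheets, which is Batchelor's picture. The axially symmetric counterpart of
\eqref{main2}, with swirl, is Theorem~\ref{T4}.

We do not determine the shape of the eddies or the values of the constants, and we do
not prove that the energies stay bounded as $\nu\to0$. The powers of $\nu$ above are
not claimed to be optimal. Theorem~\ref{T2} does not cover nonzero fluxes through the
$\Gamma_j$, for which solutions exist by \cite{KPR} (see also \cite{Zhang}).

The method comes from the solution of Leray's problem by Korobkov, Pileckas and Russo
\cite{KPR}. There Bernoulli's law on regular stream lines of a limit Euler flow traps
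the level lines of the total head pressure in thin layers, and the Coarea formula in
these layers gives a contradiction. We use the head pressure, the regular cycles and
the Coarea formula in the same way, but at fixed $\nu$, and for the level lines of the
vorticity. These lines cannot be trapped, so they must cross the stream lines, and
Bernoulli's law limits the number of values of $\omega$ for which this can happen. The
behaviour of the head pressure along level lines of the vorticity was first exploited
by Amick \cite{Amick}.

Section~2 collects elementary and known estimates. In Subsections~3.1 and~3.2 we prove
Theorem~\ref{T1}, in a form that allows a weight. Theorems~\ref{T2} and~\ref{T3} are
deduced in Subsections~3.3 and~3.4. Section~4 is devoted to axially symmetric flows.

\section{Notation and auxiliary results}

\subsection{Level sets}

We write $\nabla^\perp=(-\partial_2,\partial_1)$ and $\osc_Kf=\sup_Kf-\inf_Kf$; $|A|$ is
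the Lebesgue measure of $A$. The letters $c,C$ denote positive constants depending only
on $\Omega$ and $\av$. By Sard's theorem almost every value of a $C^\infty$-function is
regular. For Lipschitz $f$ and Borel $g\ge0$ we have the Coarea formula
\[
\int g\,|\nabla f|\,dx=\int_\R\Big(\int_{\{f=t\}}g\,ds\Big)dt .
\]

\begin{lem}\label{Lcirc}
Let $D\subset\R^2$ be a bounded Lipschitz domain, $\varphi\in C^2(\bar D)$ and
$0\le b\in C^1(\bar D)$. If $I$ is a finite union of bounded intervals, then
\[
\int_{\{\varphi\in I\}}b|\nabla\varphi|^2dx\le\kappa|I|,\qquad
\kappa=\int_D|\dv(b\nabla\varphi)|\,dx+\int_{\partial D}b|\nabla\varphi|\,ds .
\]
\end{lem}

\begin{proof}
Put $\chi(t)=|I\cap(-\infty,t)|$, so that $0\le\chi\le|I|$, and integrate
$\chi(\varphi)\dv(b\nabla\varphi)$ by parts.
\end{proof}

\subsection{Known estimates for solutions}

In this subsection $\Omega$ is a smooth bounded domain in $\R^n$, $n=2,3$, and $\ue$
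is a solution of \eqref{NS}.

\begin{lem}[cf.\ \cite{Hopf}, \cite{Wang}]\label{LHopf}
If $\av\cdot\n=0$, then $\|\nabla\ue\|_{L^2(\Omega)}\le C\nu^{-1/2}$.
\end{lem}

\begin{proof}
Let $\rho=\dist(\cdot,\partial\Omega)$, extend $\av$ smoothly into $\Omega$, and let
$\chi$ be a cut-off function equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For small
$\delta$ put
\[
\Av=\nabla^\perp\big(\chi(\rho/\delta)\,\rho\;\av\cdot\nabla^\perp\rho\big)\ \ (n=2),\qquad
\Av=\curl\big(\chi(\rho/\delta)\,\rho\;\av\times\nabla\rho\big)\ \ (n=3).
\]
This solenoidal field equals $\av$ on $\partial\Omega$, vanishes for $\rho>\delta$, and
satisfies $|\Av|+\delta|\nabla\Av|\le C$. For $\we=\ue-\Av$ we have
$\|\we\|_{L^2(\{\rho<\delta\})}\le C\delta\|\nabla\we\|_{L^2}$, and therefore
\begin{align*}
\nu\|\nabla\we\|_{L^2}^2&=-\nu\int_\Omega\nabla\Av:\nabla\we\,dx
-\int_\Omega((\we+\Av)\cdot\nabla)\Av\cdot\we\,dx\\
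&\le C(\nu\delta^{-1/2}+\delta^{1/2})\|\nabla\we\|_{L^2}+C\delta\|\nabla\we\|_{L^2}^2 .
\end{align*}
It remains to take $\delta=c\nu$ with $c$ small.
\end{proof}

\begin{lem}\label{Lreg}
$\|\ue\|_{C^2(\bar\Omega)}\le CM^{31}$, where $M=\nu^{-1}+\|\nabla\ue\|_{L^2(\Omega)}$.
\end{lem}

\begin{proof}
The estimates for the Stokes problem \cite[Theorem IV.6.1]{Galdi} give
\[
\|\ue\|_{W^{l+2,q}}\le C(l,q)\big(1+\nu^{-1}\|(\ue\cdot\nabla)\ue\|_{W^{l,q}}\big),
\qquad 1<q<\infty .
\]
Start from $\|\ue\|_{W^{1,2}}\le CM$ and take successively
$(l,q)=(0,\frac32),(0,2),(0,6),(1,6)$. At each step the Sobolev embedding bounds the
convective term by the square of the preceding norm. The resulting exponents of $M$ are
$3,7,15,31$, and $W^{3,6}(\Omega)\subset C^2(\bar\Omega)$.
\end{proof}

\section{The plane case}

\subsection{Bernoulli's law with a viscous remainder}

In terms of the total head pressure $\Phi=p+\frac12|\ue|^2$ the momentum equation reads
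\begin{equation}\label{head}
\nabla\Phi=\omega\nabla\psi+\nu\nabla^\perp\omega .
\end{equation}
With Section~4 in mind we work under the following more general assumption.

\medskip
(H) \ $D\subset\R^2$ is a bounded domain whose complement has $N+1$ connected components
$F_0,\dots,F_N$. The functions $\varphi,\theta,\Theta,b\in C^\infty(D)$ satisfy
$\varphi\in C(\bar D)$, $b>0$, and
\begin{equation}\label{H}
\nabla\Theta=\theta\nabla\varphi+\nu b\nabla^\perp\theta\quad\text{in }D .
\end{equation}

Taking the curl of \eqref{H} gives
\begin{equation}\label{adv}
\nabla^\perp\varphi\cdot\nabla\theta=\nu\dv(b\nabla\theta).
\end{equation}
Conversely, if $D$ is simply connected, then \eqref{adv} implies \eqref{H} with some
$\Theta$.

Let $s\in\R$, and let $\gamma$ be a smooth arc with unit tangent $\tau$ on which either
$\varphi$ is constant or $\theta=s$. In both cases $(\theta-s)\partial_\tau\varphi=0$, so
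\begin{equation}\label{Bern}
\partial_\tau(\Theta-s\varphi)=\nu b\,\nabla^\perp\theta\cdot\tau\quad\text{on }\gamma .
\end{equation}
This is the form of Bernoulli's law that we need.

\begin{lem}\label{Lopen}
Assume {\rm(H)}, and let $s$ be a regular value of $\theta$. Then no connected component
of $\{\theta=s\}$ is contained in a compact subset of $D$.
\end{lem}

\begin{proof}
Such a component would be a smooth closed curve $\gamma$. Integrating \eqref{Bern} along
it, we would get $\int_\gamma b|\nabla\theta|\,ds=0$, whereas $\nabla\theta\ne0$ on $\gamma$.
\end{proof}

\subsection{The oscillation in an eddy}

Let us first explain the idea. Take two closed stream lines, one inside the other. Up to
the viscous remainder, $\Theta$ is constant on each of them. If a level line
$\{\theta=s\}$ joins them, then, again up to the remainder, the difference of the two
constants is $s$ times the difference of the values of $\varphi$. This determines $s$. By
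Lemma~\ref{Lopen} all the regular level lines that start inside have to get out, so they
all carry nearly the same value of $s$. The Coarea formula will control the remainders.

Assume (H), and let $G\subset D$ be an eddy of $\varphi$, i.e., let \eqref{eddy} hold with
$\varphi$ in place of $\psi$. Put $d=\min(\varphi-\alpha,\beta-\varphi)$ in $G$. Then
$G_h=\{d>h\}$, and for $h>0$ the closure of $G_h$ is a compact subset of $G$. Set
\[
m(h)=\sup\big\{\osc_K\theta:\ K\text{ is a component of }G_h\big\},
\]
with $m(h)=0$ if $G_h$ is empty. This function is nonincreasing.

\begin{lem}\label{LCacc}
Let $h,\eta>0$ and let $K_0$ be a component of $G_h$. Then
\[
\int_{K_0\cap\{d>h+\eta\}}b|\nabla\theta|^2dx\le
\frac{4m(h)^2}{\eta^2}\int_{K_0\cap\{d<h+\eta\}}b|\nabla\varphi|^2dx .
\]
\end{lem}

\begin{proof}
Let $g=\min\{(d-h)/\eta,1\}$ in $K_0$ and $g=0$ elsewhere, and fix $s_0\in\theta(K_0)$.
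Multiply \eqref{adv} by $g^2(\theta-s_0)$ and integrate. Since $g$ is a Lipschitz function
of $\varphi$ in $K_0$, the left side gives
$-\frac12\int(\theta-s_0)^2\,\nabla^\perp\varphi\cdot\nabla g^2\,dx=0$. Hence
\[
\int bg^2|\nabla\theta|^2dx=-2\int bg(\theta-s_0)\nabla g\cdot\nabla\theta\,dx,
\]
and the Cauchy--Schwarz inequality yields the claim.
\end{proof}

The following lemma is the heart of the proof.

\begin{lem}\label{Lkey}
Let $h,\eta>0$ and $E=\int_{G\cap\{h<d<h+4\eta\}}b|\nabla\varphi|^2dx$. Then
\[
m(h+4\eta)^2\le48(N+1)\,\frac{\nu E}{\eta^3}\,m(h)^2 .
\]
\end{lem}

\begin{proof}
Let $K$ be a component of $G_{h+4\eta}$ with $\mu=\osc_K\theta>0$, and let $K_0$ be the
component of $G_h$ containing $K$. Write $m=m(h)$. Then $m\ge\mu$, and $E>0$ because $d$
takes all values from $(h,h+4\eta)$ in $K_0$. By Lemma~\ref{LCacc},
\begin{equation}\label{I}
Z:=\int_{K_0\cap\{d>h+\eta\}}b|\nabla\theta|^2dx\le\frac{4m^2E}{\eta^2}.
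\end{equation}

\emph{Step 1: regular cycles.} The Coarea formula and \eqref{I} give
\[
\int_{h+\eta}^{h+4\eta}\Big(\int_{K_0\cap\{d=t\}}b|\nabla\theta|\,ds\Big)dt
\le\sqrt{ZE}\le\frac{2mE}{\eta}.
\]
So we can choose $t_1\in(h+\eta,h+2\eta)$ and $t_2\in(h+3\eta,h+4\eta)$ such that
$\alpha+t_i$ and $\beta-t_i$ (when finite) are regular values of $\varphi$, and
\begin{equation}\label{B}
B:=\sum_{i=1}^2\int_{K_0\cap\{d=t_i\}}b|\nabla\theta|\,ds\le\frac{4mE}{\eta^2}.
\end{equation}
Let $U_i$ be the component of $G_{t_i}$ containing $K$. Then $\bar U_2\subset U_1$ and
$\bar U_1\subset K_0\cap\{d>h+\eta\}$. The boundary of $U_i$ consists of finitely many
disjoint smooth closed curves, and $\varphi$ is constant on each of them. Since $U_i$ is
connected, every component of $\R^2\setminus\bar U_i$ is bounded by exactly one of these
curves.

Denote by $W_{ij}$ the component of $\R^2\setminus\bar U_i$ containing $F_j$, and put
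$S_{ij}=\partial W_{ij}$. Note that $W_{1j}\subset W_{2j}$. Fix points $P_{ij}\in S_{ij}$
and set
\[
\delta_j=\varphi(P_{2j})-\varphi(P_{1j}),\qquad
s_j=\frac{\Theta(P_{2j})-\Theta(P_{1j})}{\delta_j},\qquad j=0,\dots,N .
\]
Here $|\delta_j|\ge t_2-t_1\ge\eta$, because $d$ is a $1$-Lipschitz function of $\varphi$.

\emph{Step 2: crossing level lines.} Let $s\in\theta(K)$ be a regular value of $\theta$,
and let $\gamma$ be a component of $\{\theta=s\}$ meeting $K$. The set
$\R^2\setminus\bigcup_jW_{1j}$ is a compact subset of $D$. So, by Lemma~\ref{Lopen},
$\gamma$ enters some $W_{1j}$. Consequently $\gamma$ contains an arc $\gamma'$ that starts
on $S_{2j}\subset U_1$ and ends at its first point on $S_{1j}$.

The arc $\gamma'$ may leave $U_1$ through another curve $S\subset\partial U_1$, but then it
has to come back through the same curve. Follow $\gamma'$, and whenever it reaches such a
curve $S$, move along $S$ to the last point of $\gamma'$ on $S$ and continue from there.
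Add an arc of $S_{2j}$ at the beginning and an arc of $S_{1j}$ at the end. We obtain a path
from $P_{2j}$ to $P_{1j}$ made of finitely many nonoverlapping arcs of
$\gamma\cap\bar U_1$ and of arcs lying on distinct curves of
$\partial U_1\cup\partial U_2$. Integrating \eqref{Bern} along this path, we find
\begin{equation}\label{s}
|s-s_j|\le\frac\nu\eta\big(B+L(s)\big),\qquad
L(s)=\int_{\bar U_1\cap\{\theta=s\}}b|\nabla\theta|\,ds .
\end{equation}

\emph{Step 3: counting the values.} By the Coarea formula, the integral of $L$ over $\R$
does not exceed $Z$. The set $\theta(K)$ is an interval of length $\mu$. Hence the regular
values $s\in\theta(K)$ with $L(s)\le2Z/\mu$ form a set of measure at least $\mu/2$. By
\eqref{s} this set is covered by $N+1$ intervals of length $2\nu(B+2Z/\mu)/\eta$. Using
\eqref{I}, \eqref{B} and $\mu\le m$, we conclude that
\[
\mu^2\le4(N+1)\frac\nu\eta\,(B\mu+2Z)\le48(N+1)\frac{\nu E}{\eta^3}m^2 .\qedhere
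\]
\end{proof}

\begin{lem}\label{Lexp}
Assume {\rm(H)}. Let $K$ be a component of $G_h$, $h>0$, and let
$E=\int_{G\setminus G_h}b|\nabla\varphi|^2dx$. Then
\[
\osc_K\theta\le\exp\big(1-c_N\sqrt{h^3/(\nu E)}\,\big)\osc_G\theta .
\]
\end{lem}

\begin{proof}
Divide $(h/2,h)$ into $l$ intervals of length $4\eta$, so that $\eta=h/(8l)$, and apply
Lemma~\ref{Lkey} to each. The corresponding energies satisfy $E_1+\dots+E_l\le E$, whence
$E_1\cdots E_l\le(E/l)^l$. Thus
\[
m(h)\le(l/\Lambda)^l\,m(h/2),\qquad \Lambda^2=\frac{h^3}{48\cdot8^3(N+1)\nu E}.
\]
Take for $l$ the integer part of $\Lambda/e$. This gives
$m(h)\le e^{1-\Lambda/e}\osc_G\theta$, which is trivially true also when $l=0$. Finally,
$e\sqrt{48\cdot8^3}<430$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{head}, assumption (H) holds with $D=\Omega$ and
$(\varphi,\theta,\Theta,b)=(\psi,\omega,\Phi,1)$. So Lemma~\ref{Lexp} is \eqref{main1}.
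By Lemma~\ref{Lcirc},
\[
\|\ue\|^2_{L^2(G\setminus G_h)}\le2h\kappa,\qquad
\kappa=\|\omega\|_{L^1(\Omega)}+\|\av\|_{L^1(\partial\Omega)},
\]
and therefore
\begin{equation}\label{main3}
\osc_K\omega\le\exp\big(1-c_Nh/\sqrt{2\nu\kappa}\,\big)\osc_G\omega .
\end{equation}
If $\av\cdot\n=0$, then $\kappa\le C\nu^{-1/2}$ and $|\omega|\le C\nu^{-31}$ by
Lemmas~\ref{LHopf} and~\ref{Lreg}. This proves \eqref{main2}.
\end{proof}

\begin{rem}
When $\kappa$ is bounded, \eqref{main3} gives decay on the scale $h\sim\nu^{1/2}$ of a
Prandtl boundary layer. Lemma~\ref{Lexp} involves no boundary condition. Hence
\eqref{main1} holds in any bounded finitely connected part of a steady flow that has a
stream function, for instance in the wake of an obstacle.
\end{rem}

\subsection{The polynomial a priori estimate}

\begin{proof}[Proof of Theorem \ref{T2}]
Put $J=\|\nabla\ue\|_{L^2}$. We may assume that $J\ge1/\nu\ge2$. Then $\kappa\le CJ$,
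$\|\ue\|_{L^1}\le CJ$ and $|\omega|\le CJ^{31}$. By \eqref{flux} there is a fixed smooth
extension of $\av$ of the form $\Av=\nabla^\perp\Psi$. Multiplying the momentum equation by
$\ue-\Av$ and using $(\ue\cdot\nabla)\ue=\frac12\nabla|\ue|^2-\omega\nabla\psi$, we get
\begin{equation}\label{en}
\nu J^2\le C\nu J+\Big|\int_\Omega\omega\,\Av\cdot\nabla\psi\,dx\Big| .
\end{equation}

The set $\Sigma=\psi(\partial\Omega)$ is a union of $N+1$ closed intervals of total length
at most $\|\av\|_{L^1(\partial\Omega)}$. Let $d=\dist(\psi,\Sigma)$. By \eqref{main3} there
is a constant $C_1$ such that $\osc_K\omega\le C$ on each component $K$ of $\{d>h\}$,
provided $h\ge h_0:=C_1\sqrt{\nu J}\ln J$. Choose $h\in(h_0,2h_0)$ so that the finitely many
numbers at distance $h$ from $\Sigma$ are regular values of $\psi$.

Each such $K$ is then bounded by smooth closed curves. On each curve $\psi$ is constant, and
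the flux of $\Av=\nabla^\perp\Psi$ through it is zero. So
$\int_K\Av\cdot\nabla\psi\,dx=0$, and we may subtract a constant from $\omega$ in $K$.
Summing over the components, we obtain
\[
\Big|\int_{\{d>h\}}\omega\,\Av\cdot\nabla\psi\,dx\Big|\le C\|\ue\|_{L^1}\le CJ .
\]
On the remaining set Lemma~\ref{Lcirc} gives
$\int_{\{d\le h\}}|\nabla\psi|^2dx\le C(1+h)J$, so that
\[
\Big|\int_{\{d\le h\}}\omega\,\Av\cdot\nabla\psi\,dx\Big|\le CJ^{3/2}(1+h)^{1/2}.
\]
Since $\nu J\ge1$, we have $1+h\le C\sqrt{\nu J}\ln J$, and \eqref{en} becomes
\[
\nu J^2\le CJ^{3/2}(\nu J)^{1/4}(\ln J)^{1/2},\qquad\text{that is,}\qquad
J\le C\nu^{-3}\ln^2J .
\]
In particular $J\le C\nu^{-6}$. Hence $\ln J\le C\ln(1/\nu)$, and the theorem follows.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose stream functions $\psi_k$ of $\ve_k$ with $\psi_k\rightharpoonup\psi$ in
$W^{1,2}(\Omega)$. Their traces converge in $L^2(\partial\Omega)$ and have bounded
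tangential derivatives, so they converge uniformly. Thus
$\Sigma_k=\psi_k(\partial\Omega)\to\Sigma$ in the Hausdorff metric.

The field $\ve_k$ solves the Navier--Stokes system with viscosity $\nu_k/M_k\le\nu_k$ and
is bounded in $L^2$. Its vorticity $\omega_k$ satisfies $|\omega_k|\le C\nu_k^{-124}$ by
Theorem~\ref{T2} and Lemma~\ref{Lreg}. So \eqref{main1} shows that for every fixed $h>0$
\begin{equation}\label{osck}
\sup\big\{\osc_K\omega_k:\ K\text{ is a component of }\{\dist(\psi_k,\Sigma_k)>h\}\big\}\to0 .
\end{equation}

Let $\Rg\subset\Omega$ be the open set of points having a neighbourhood in which $\omega_k$
converges uniformly to a constant. In $\Rg$ the function $\psi$ is smooth and $\Delta\psi$ is
locally constant. By interior estimates for the Laplacian, $\ve_k\to\ve$ locally uniformly in
$\Rg$. Extend $\ve$ and $f=\dist(\psi,\Sigma)\in W^{1,2}_0(\Omega)$ by zero to $\R^2$; then
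$|\nabla f|\le|\ve|$. Fix $r_0>0$ so small that a disc of radius $2r_0$ contains none of the
$\Gamma_j$. For fixed $x$, the function $f$ is absolutely continuous on $\partial B_\rho(x)$
for almost all $\rho$.

\emph{Step 1.} Let $r\le r_0$, and suppose that $\min_{\partial B_\rho(x)}f>0$ for a set of
$\rho\in(r,2r)$ of positive measure. We claim that $B_r(x)\subset\Rg$.

For almost all these $\rho$ the circle lies in $\Omega$, and hence so does the disc. By
Rellich's theorem and Fatou's lemma, every subsequence has a further subsequence and one such
radius $\rho$ for which $\psi_k$ converges to $\psi$ in $L^2(\partial B_\rho)$ and is bounded
in $W^{1,2}(\partial B_\rho)$. The convergence on this circle is then uniform. So, for some
$h>0$ and all large $k$, the circle lies in one component of $\{\dist(\psi_k,\Sigma_k)>h\}$.
By \eqref{osck} and the maximum principle for \eqref{adv}, $\osc_{B_\rho}\omega_k\to0$.
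Since $\omega_k\to\Delta\psi$ in the sense of distributions, $\Delta\psi$ is constant in
$B_\rho$ and the convergence is uniform there. The limit does not depend on the subsequence,
so the whole sequence converges uniformly in $B_r(x)$.

\emph{Step 2.} Now let $r\le r_0$ and $B_r(x)\not\subset\Rg$. By Step~1, $f$ has a zero on
almost every circle $\partial B_\rho(x)$, $r<\rho<2r$, and so
$f\le\int_{\partial B_\rho}|\nabla f|\,ds$ on that circle. Integrating in $\rho$ and using
the Poincar\'e inequality, we get
\begin{equation}\label{mean}
\frac1{r^2}\int_{B_{2r}(x)}f\,dy\le C\|\ve\|_{L^2(B_{2r}(x))}.
\end{equation}
Letting $r\to0$ shows that $f=0$ almost everywhere outside $\Rg$.

Next let $x\in\Rg$ and $\delta=\dist(x,\partial\Rg)\le r_0/2$. The field $\nabla\psi$ is
harmonic in $B_\delta(x)$, whence $\osc_{B_{\delta/2}(x)}f\le C\|\ve\|_{L^2(B_\delta(x))}$.
Together with \eqref{mean} for $r=2\delta$ this gives
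$f(x)\le C\|\ve\|_{L^2(B_{4\delta}(x))}$. Hence $f(x)\to0$ as $x\to\partial\Rg$, and the set
$\E=\{x\in\Rg:f(x)>0\}$ has the properties (i)--(iii).
\end{proof}

The proof used the boundary only through the uniform convergence of $\psi_k$ on it. It
therefore applies also to any smooth subdomain with this property, and so to closed stream
lines on which $\psi$ takes values in $\Sigma$. For smooth limits we obtain the conclusion of
\cite{GXX} from weak convergence alone.

\begin{cor}
Suppose in Theorem~\ref{T3} that $\av\cdot\n=0$ and $\ve\in C^1(\Omega)$. Then $\curl\ve$ is
constant in $\Omega$.
\end{cor}

\begin{proof}
Now $\Sigma$ is finite, $\psi\in C^2(\Omega)$, and $\E=\{\psi\notin\Sigma\}$ by (i) and (ii).
Let $\omega=\Delta\psi$ and $\omega(x)\ne0$. We may suppose that $\partial_2^2\psi\ne0$ in a
small square centred at $x$. Every vertical segment of the square then contains only finitely
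many points outside $\E$. So the continuous function $\omega$ is constant on each segment.
Each segment meets $\E$, so this constant is a locally constant function of $x_1$. Thus
$\omega$ is constant near $x$. For $\lambda\ne0$ the set $\{\omega=\lambda\}$ is therefore both
open and closed in $\Omega$, and the assertion follows.
\end{proof}

\section{Axially symmetric case}

Let $r,\vartheta,z$ be cylindrical coordinates, and let $\Omega\subset\R^3$ be a smooth bounded
axially symmetric domain. Suppose that its meridian section $D\subset\{(r,z):r>0\}$ is simply
connected; balls, spherical shells and solid tori are examples. Let $\av$ be smooth and axially
symmetric, with $\av\cdot\n=0$. An axially symmetric solution of \eqref{NS} has a stream function
$\psi$ with
\[
\nabla^\perp\psi=r(u_r,u_z)\ \text{ in }D,\qquad\psi=0\ \text{ on }\partial D .
\]
Here and below $\nabla$, $\nabla^\perp$ and $\dv$ are the plane operators in the variables $(r,z)$.
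Put $\sigma=ru_\vartheta$ and $\zeta=(\partial_zu_r-\partial_ru_z)/r$. Batchelor \cite{Batchelor}
predicted that both quantities become constant on closed meridional stream lines. The main result
of the section confirms this.

\begin{theo}\label{T4}
For every axially symmetric solution of \eqref{NS}, every $h>0$ and every component $K$ of
$\{|\psi|>h\}$,
\[
\osc_K\sigma+\osc_K\zeta\le C\nu^{-127}\exp\big(-c\,h\,\nu^{-1/4}\big),
\]
where $c,C>0$ depend only on $\Omega$ and $\av$.
\end{theo}

\begin{proof}
The function $\zeta$ is, up to sign, a component of the spatial gradient of $\curl\ue$. So
Lemmas~\ref{LHopf} and~\ref{Lreg} give $|\ue|+|\sigma|+|\zeta|\le C\nu^{-31}$. We may therefore
assume that $h\ge C_1\nu^{1/4}$, with $C_1\ge1$ as large as we wish. For definiteness let $\psi>h$
in $K$. Put $\varepsilon=h/10$ and $\varphi_\pm=\psi\pm2\nu z$, and take $C_1$ so large that
$|\varphi_\pm-\psi|\le\varepsilon/2$.

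The usual equations for $\sigma$ and $\zeta$, multiplied by $r$, take the form
\begin{align}
\nabla^\perp\varphi_-\cdot\nabla\sigma&=\nu\dv(r\nabla\sigma),\label{sig}\\
\nabla^\perp\varphi_+\cdot\nabla\zeta&=\nu\dv(r\nabla\zeta)+r^{-3}\partial_z\sigma^2 .\label{zet}
\end{align}
Further, $\dv(r\nabla\varphi_\pm)=2ru_z-r^3\zeta$, and the norm of this function in $L^1(D)$ is at
most $C\|\ue\|_{W^{1,1}(\Omega)}\le C\nu^{-1/2}$. By Lemma~\ref{Lcirc}, for any interval $I$,
\begin{equation}\label{axc}
\int_{\{\varphi_\pm\in I\}}r|\nabla\varphi_\pm|^2\,dr\,dz\le C\nu^{-1/2}|I| .
\end{equation}

\emph{Step 1: the swirl.} By \eqref{sig}, assumption (H) holds in $D$ with $N=0$,
$\varphi=\varphi_-$, $\theta=\sigma$ and $b=r$. The component of $\{\varphi_->\varepsilon\}$
containing $K$ is an eddy. Let $K_1$ be the component of $\{\varphi_->2\varepsilon\}$ containing
$K$. Lemma~\ref{Lexp} and \eqref{axc} give
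\[
\osc_{K_1}\sigma\le Q:=C\nu^{-31}\exp(-c\,h\,\nu^{-1/4}).
\]

\emph{Step 2: removing the source from \eqref{zet}.} Choose a regular value
$t\in(4\varepsilon,5\varepsilon)$ of $\varphi_+$, and let $U$ be the component of
$\{\varphi_+>t\}$ containing $K$. Then $\bar U\subset K_1$. Let $D'$ be the domain enclosed by the
outer boundary curve of $U$. Since $D$ is simply connected, $\overline{D'}\subset D$, and the
maximum principle for \eqref{sig} gives $\osc_{D'}\sigma\le Q$.

Integrating $\partial_r\psi=ru_z$ from $\partial D$, we see that $|\psi|\le Cr^2\nu^{-31}$ in $D$.
On $\partial D'$ we have $\psi\ge3\varepsilon$. So $r\ge c\nu^{16}$ on $\partial D'$, and hence in
$D'$. Fix $\sigma_0\in\sigma(D')$ and put $F=r^{-3}(\sigma^2-\sigma_0^2)$. Then
$|F|\le C\nu^{-79}Q$ in $D'$. Let $\zeta'$ be the solution of
\[
\nabla^\perp\varphi_+\cdot\nabla\zeta'=\nu\dv(r\nabla\zeta')+\partial_zF\ \text{ in }D',\qquad
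\zeta'=0\ \text{ on }\partial D' .
\]

We estimate $\zeta'$ by Stampacchia's truncation. Put $\lambda=\nu\min_{\overline{D'}}r$ and test
the equation with $(\zeta'-k)_+$, $k\ge0$. The drift term disappears, and
\[
\|\nabla(\zeta'-k)_+\|_{L^2}\le\lambda^{-1}\|F\|_{L^\infty}\,|\{\zeta'>k\}|^{1/2}.
\]
By the embedding $W^{1,1}_0\subset L^2$, the function $y(k)=\int_{D'}(\zeta'-k)_+\,dr\,dz$ satisfies
$y\le C\lambda^{-1}\|F\|_{L^\infty}(-y')^{3/2}$, where $-y'\le|D|$. Hence $y(k)=0$ for
$k\ge C\lambda^{-1}\|F\|_{L^\infty}$. The same applies to $-\zeta'$, so
\begin{equation}\label{zp}
\|\zeta'\|_{L^\infty(D')}\le C\nu^{-96}Q .
\end{equation}

\emph{Step 3: the vorticity.} The function $\theta=\zeta-\zeta'$ satisfies \eqref{adv} with
$\varphi=\varphi_+$ and $b=r$ in the simply connected domain $D'$, so (H) holds there. The set $U$
is an eddy of $\varphi_+$ in $D'$, with $\alpha=t$ and $\beta=+\infty$, and
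$\varphi_+>t+4\varepsilon$ in $K$. By Lemma~\ref{Lexp} and \eqref{axc},
\[
\osc_K\theta\le e\cdot\exp(-c\,h\,\nu^{-1/4})\big(C\nu^{-31}+2\|\zeta'\|_{L^\infty}\big).
\]
Combining this with \eqref{zp} and Step~1 completes the proof.
\end{proof}

\end{document}
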